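\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defin}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}

\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ch}{\mathcal C}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Opp}{Opp}
\DeclareMathOperator{\pos}{pos}

\begin{document}

\begin{abstract}
We identify the Poisson boundary of every finite entropy random walk on a CAT(0) group with a space of chambers at infinity, provided that the irreducible factors of the space satisfy the rank rigidity alternative. No moment condition is needed. By recent work of Cavallucci, Lytchak and Stadler, the proviso holds whenever the space is irreducible or has totally disconnected isometry group. The main tool is a strip criterion, valid for all countable groups, which uses neither moments nor contracting elements.

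In the opposite direction, we show that if one compact space realizes the Poisson boundaries of all finite entropy walks on a group, then the group is $C^*$-simple modulo its hyper-FC-centre. In particular, a finitely generated amenable group has such a space only if it is virtually nilpotent.
\end{abstract}

\title{The Poisson boundary of CAT(0) groups without moment conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $\mu$ be a probability measure on a countable group $G$ which is \emph{generating}, meaning that its support generates $G$ as a semigroup. Independent increments $g_i$ of law $\mu$ define the random walk
$$w_n=g_1g_2\cdots g_n .$$
Its behaviour at infinity, or equivalently the space of bounded $\mu$-harmonic functions, is described by the \emph{Poisson boundary}. The identification problem, which goes back to Furstenberg \cite{Fur71}, asks for a geometric model of this measure space.

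The two general methods for this problem, the ray and strip criteria of Kaimanovich \cite{Kai00}, need control on the length of the increments. For groups acting properly and cocompactly on CAT(0) spaces, Karlsson and Margulis \cite{KM99} used the ray criterion to treat measures with finite first moment.

Chawla, Forghani, Frisch and Tiozzo \cite{CFFT22} showed that finite entropy alone suffices for hyperbolic and acylindrically hyperbolic groups, which include the non-elementary CAT(0) groups with a rank one element. They later did the same for Zariski dense discrete subgroups of semisimple Lie groups \cite{CFFT25}, and Frisch and Silva \cite{FS23} treated wreath products when the lamps stabilize. Finite entropy cannot be dropped, even for free groups \cite{CF25}. This leaves two questions. Is there a general criterion that needs only finite entropy? And on which groups can the boundary be identified for all such measures?

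In this paper we prove such a criterion, apply it to CAT(0) groups of arbitrary rank, and find an obstruction that excludes all amenable groups apart from the trivial cases.

Let $G$ act \emph{geometrically} (properly, cocompactly and by isometries) on a proper CAT(0) space $X$. We always replace $X$ by a minimal invariant closed convex subset. It then splits canonically as
$$X=E\times Y_1\times\dots\times Y_m,$$
with $E$ Euclidean and each $Y_i$ irreducible and non-Euclidean. A factor $Y$ has \emph{rank one} if some isometry of $Y$ has an axis that bounds no flat half-plane; we then put $\Ch(Y):=\partial Y$. It has \emph{building type} if its Tits boundary is a thick irreducible spherical building of rank at least two; we then let $\Ch(Y)$ be the space of chambers. We call $X$ \emph{rank rigid} if every $Y_i$ is of one of these two kinds, and we set
$$\Ch(X):=\Ch(Y_1)\times\dots\times\Ch(Y_m).$$

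\begin{thm}\label{T:main}
Let $G$ act geometrically on a rank rigid proper CAT(0) space $X$, and let $\mu$ be a generating measure on $G$. Then $\Ch(X)$ carries a unique $\mu$-stationary measure $\nu$. If $\mu$ has finite entropy, then $(\Ch(X),\nu)$ is the Poisson boundary of $(G,\mu)$.
\end{thm}

The space need not be geodesically complete, the actions on the factors need not be discrete, and the Euclidean factor need not split off the group. Cavallucci, Lytchak and Stadler have recently announced rank rigidity for geometric actions \cite{CLS26a,CLS26b}, and with their result the hypothesis on $X$ is automatic in most situations.

\begin{coro}\label{C:list}
Let $G$ act geometrically on a proper CAT(0) space $X$. The conclusion of Theorem \ref{T:main} holds in each of the following cases:
\begin{enumerate}
\item $X$ is irreducible or, more generally, each $Y_i$ admits a geometric action of some group;
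\item $\Isom(X)$ is totally disconnected, or is a Lie group;
\item $G$ has no infinite commensurated subgroup of infinite index which, modulo a finite normal subgroup, is a uniform lattice in an almost connected Lie group;
\item each $Y_i$ is a symmetric space, a thick Euclidean building, or a space of rank one.
\end{enumerate}
\end{coro}

To our knowledge, the result is new already for Burger--Mozes groups, for uniform lattices of exotic affine buildings, and for the Leary--Minasyan lattices on $\R^2\times T$, with $T$ a tree \cite{LM21}. All of these fall under (4). Cases (1)--(3) are the only place where we use the preprint \cite{CLS26b}. We do not prove that every $X$ is rank rigid. What remains is a question of geometry, about totally disconnected factors that $G$ couples irreducibly with a Lie factor.

The probabilistic part of Theorem \ref{T:main} has nothing to do with curvature. Write $\check\mu(g):=\mu(g^{-1})$, and give $\R^d$ the sup norm. A \emph{quasi-cocycle} on a $G$-space $B$ is a measurable map $\beta:G\times B\to\R^d$ for which $\beta(gh,\xi)-\beta(g,\xi)-\beta(h,g^{-1}\xi)$ is bounded.

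\begin{thm}\label{T:strip}
Let $\mu$ be a generating measure of finite entropy on a countable group $G$. Let $(B_+,\nu_+)$ be a $\mu$-boundary and $(B_-,\nu_-)$ a $\check\mu$-boundary, with quasi-cocycles $\beta_\pm:G\times B_\pm\to\R^d$. Let $(\eta,\xi)\mapsto S(\eta,\xi)$ be a measurable equivariant map from $B_-\times B_+$ to the non-empty subsets of $G$. Suppose that for $\nu_-\otimes\nu_+$-almost every $(\eta,\xi)$:
\begin{enumerate}
\item[(S1)] the function $g\mapsto\beta_+(g,\xi)-\beta_-(g,\eta)$ is bounded on $S(\eta,\xi)$;
\item[(S2)] for every $R$, the set $\{g\in S(\eta,\xi):|\beta_+(g,\xi)|\le R\}$ is finite.
\end{enumerate}
Then $B_+$ and $B_-$ are the Poisson boundaries of $\mu$ and $\check\mu$.
\end{thm}

Thus the growth and moment assumptions in Kaimanovich's criterion are replaced by coordinates on the strip that can be read from either end. For a non-elementary hyperbolic group, take for $S(\eta,\xi)$ the union of the geodesics from $\eta$ to $\xi$, and for $\beta_\pm$ the Busemann quasi-cocycles with opposite signs. This recovers \cite[Theorem 1.1]{CFFT22}.

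Our last result shows that theorems of this kind have a real limit. A \emph{universal boundary} for $G$ is a compact metrizable $G$-space $K$ with a point $x$ such that, for every generating $\mu$ of finite entropy, $w_nx$ converges almost surely and the limit realizes the Poisson boundary. The Gromov compactification of a non-elementary hyperbolic group is an example, and we will see that the groups in Theorem \ref{T:main} have one too. Recall that the \emph{hyper-FC-centre} of $G$ is the smallest normal subgroup $Z$ such that $G/Z$ has no non-trivial finite conjugacy class.

\begin{thm}\label{T:obstruction}
If a countable group $G$ with hyper-FC-centre $Z$ has a universal boundary, then $G/Z$ is $C^*$-simple. In particular, every amenable normal subgroup of $G$ lies in $Z$, and a finitely generated amenable group has a universal boundary if and only if it is virtually nilpotent.
\end{thm}

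Here the trivial group counts as $C^*$-simple. For instance, $\mathrm{SL}_d(\Z)\ltimes\Z^d$ has no universal boundary when $d\geq2$. Neither has $\Z/2\Z\wr\Z^d$, so the stabilization hypothesis of \cite{FS23} cannot be removed by choosing a better metrizable compactification. Lattices in Sol have none, although they act properly on $\mathbb H^2\times\mathbb H^2$, so Theorem \ref{T:main} fails for general proper actions.

Chawla and Frisch \cite{CF25} proved non-realizability when infinite entropy is allowed, and Zhang \cite{Zha26} has related finite entropy examples on locally finite groups. A link between $C^*$-simplicity and Poisson boundaries of generic measures was found by Alpeev \cite{Alp}.

\subsection{Sketch of the argument}

We follow the pin down strategy of \cite{CFFT22}: we record the increments at a set of bad times of small density, which costs little entropy, and we reconstruct $w_n$ from this record and the boundary point. By (S2) it is enough to find $\beta_+(w_n,\xi)$ up to an error $O(n)$. The difficulty is that the change of $\beta_+$ across a run of bad times depends on the whole future, and not only on the recorded word.

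In \cite{CFFT22} this is overcome with the pivots of Gou\"ezel \cite{Gou22}, which come from hyperbolic geometry. We use independence instead. Given the word, the change of $\beta_+$ depends only on the future, and the change of $\beta_-$ only on the past. By (S1) the two are close, so both are close to a function of the word. Doob's maximal inequality gives a set of times, of density close to one, between any two of which this holds with a uniform error.

For CAT(0) groups the strips are neighbourhoods of flats, and the coordinates are Busemann functions. The geometric work is to show, without moments, that the walk has forward and backward limit chambers and that they are opposite. The Euclidean factor needs a separate entropy estimate.

For Theorem \ref{T:obstruction} we use the record construction of \cite{FHTV19,EK23}, and we make the large jumps imitate a measure on $K$ that is invariant under an amenable subgroup. A small random sample of this measure is enough, and this keeps the entropy finite.

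\subsection{Structure of the paper}
Section \ref{S:bound} collects background on boundaries and entropy. Section \ref{S:geom} studies the action on chambers and deduces Corollary \ref{C:list} from Theorem \ref{T:main}. Theorems \ref{T:strip} and \ref{T:main} are proved in Section \ref{S:entropy}, and Theorem \ref{T:obstruction} in Section \ref{S:obstruction}.

\section{Boundaries and Entropy}\label{S:bound}

\subsection{Boundaries}
The Poisson boundary is the space of ergodic components of the time shift on sample paths, and a \emph{$\mu$-boundary} is an equivariant quotient of it. We refer to \cite{Kai00} for details. As $\mu$ is generating, a $\mu$-stationary measure $\nu$ satisfies $g\nu\le C_g\nu$ for each $g\in G$. We use the following standard facts.

\begin{enumerate}
\item[(B1)] Let $\nu$ be a stationary measure on a compact metrizable $G$-space. Almost surely there is a measure $\nu_\infty$ such that $w_n\gamma\nu\to\nu_\infty$ for all $\gamma\in G$, and $\nu=\E[\nu_\infty]$. If $\nu_\infty$ is almost surely a point mass $\delta_\xi$, then the space is a $\mu$-boundary with boundary map $\xi$. See \cite{GR85} and \cite[Chapter 2]{BQ16}.
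\item[(B2)] The action of $G$ on the product of a $\check\mu$-boundary and a $\mu$-boundary is ergodic \cite[Theorem 6.3]{Kai00}.
\item[(B3)] Let $G_0<G$ have finite index, and let $\mu_0$ be the law of the walk at its first return to $G_0$. Then $\mu_0$ is generating on $G_0$ and $H(\mu_0)\le[G:G_0]H(\mu)$. Bounded $\mu$-harmonic functions restrict to $\mu_0$-harmonic functions, and $\mu$-stationary measures are $\mu_0$-stationary. See \cite{Fur71,HLT14}.
\end{enumerate}

If $\nu_\infty$ is a point mass for every stationary measure on a given space, then the stationary measure is unique: apply the hypothesis to the average of two of them.

\subsection{Entropy}
We write $H(U)$ for the Shannon entropy of a discrete random variable and $H(U\mid V)$ for conditional entropy. Maximality of a boundary is detected by Kaimanovich's criterion.

\begin{thm}[{\cite[Theorem 4.6]{Kai00}; see also \cite[Section 2]{CFFT22}}]\label{T:criterion}
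Suppose $H(\mu)<\infty$, and let $\xi$ be the image of the sample path in a $\mu$-boundary. Then $\lim_n H(w_n\mid\xi)/n$ exists, and it vanishes exactly when this boundary is the Poisson boundary.
\end{thm}

Recording an increment on a rare event is cheap, however the event depends on the path.

\begin{lem}[{\cite[Section 2]{CFFT22}}]\label{L:rare}
Let $H(U)<\infty$ and $\epsilon>0$. There is $\delta>0$, depending only on $\epsilon$ and the law of $U$, with the following property. For any event of probability less than $\delta$, the variable equal to $U$ on this event and to a symbol $*$ elsewhere has entropy less than $\epsilon$.
\end{lem}

\section{CAT(0) Geometry and Chambers}\label{S:geom}

\subsection{CAT(0) spaces}
Let $Y$ be a proper CAT(0) space with base point $o$; see \cite{Bal95,BH99} for background. The visual boundary $\partial Y$ carries the cone topology, for which the angular metric $\angle$ is lower semicontinuous.

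For $u\in\partial Y$, let $\phi^u_t(y)$ be the point at distance $t$ from $y$ on the ray from $y$ to $u$. It is $1$-Lipschitz in $y$ and continuous in $u$. The Busemann function $h_u(y):=\lim_t(d(y,\phi^u_to)-t)$ is convex, $1$-Lipschitz, continuous in $u$, and satisfies
\begin{equation}\label{E:slope}
\lim_{t\to\infty}h_u(\phi^z_to)/t=-\cos\angle(u,z).
\end{equation}
If $Y$ is unbounded and $\Isom(Y)$ is cocompact, there is $D$ such that every point of $Y$ lies within $D$ of a ray from $o$ \cite[Corollary 3]{GO07}. We also need a form of the $\pi$-convergence of Papasoglu and Swenson \cite{PS09}.

\begin{lem}\label{L:pi}
Let $g_k\in\Isom(Y)$ and $z_k\in\partial Y$. Suppose that $g_k^{-1}o\to p$, $g_ko\to q$, $z_k\to z$ and $g_kz_k\to z'$, with all limits in $\partial Y$. Then $\angle(z,p)+\angle(z',q)\le\pi$.
\end{lem}

\begin{proof}
Let $\theta<\angle(z,p)$ and $\theta'<\angle(z',q)$. Choose $t$ so that the comparison angle at $o$ between $\phi_t^zo$ and $\phi_t^po$ exceeds $\theta$, and the one between $\phi_t^{z'}o$ and $\phi_t^qo$ exceeds $\theta'$. For $k$ large and then $T$ large, monotonicity of comparison angles shows that the triangle $o,\ g_k^{-1}o,\ \phi_T^{z_k}o$ has comparison angles greater than $\theta$ and $\theta'$ at its first two vertices. Hence $\theta+\theta'\le\pi$.
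\end{proof}

\subsection{The decomposition into factors}
We use the following results of Caprace and Monod.

\begin{thm}\label{T:CM}
Let $G$ act geometrically and minimally on a proper CAT(0) space $X$.
\begin{enumerate}
\item There is a canonical splitting $X=E\times Y_1\times\dots\times Y_m$, with $E$ Euclidean and the $Y_i$ unbounded, irreducible and non-Euclidean. Isometries preserve it up to permuting the $Y_i$. Each $\Isom(Y_i)$ acts minimally, and is totally disconnected or an almost connected simple Lie group \cite[Theorems 1.6 and 1.9, Addendum 1.8]{CM09a}.
\item A finite index subgroup of $G$ that preserves $Y_i$ has no finite orbit in $\partial Y_i$ \cite[Theorem 3.14]{CM09b}, \cite[Theorem M]{CM13}.
\item $G$ commensurates a subgroup $\Lambda\cong\Z^{\dim E}$ which acts properly on $E$ and has bounded orbits in $Y_1\times\dots\times Y_m$ \cite[Theorem 2(i) and its proof]{CM19}.
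\end{enumerate}
\end{thm}

\begin{proof}[Proof of Corollary \ref{C:list}, assuming Theorem \ref{T:main}]
We check that $X$ is rank rigid. In case (4) this is clear.

(1) By \cite[Theorem 1]{CLS26b}, if an infinite discrete group acts geometrically on a proper CAT(0) space, then it has a rank one axis, or the Tits boundary is a non-trivial join, or the Tits boundary is a thick irreducible building of rank at least two. A join decomposition of $\partial Y_i$ would split $Y_i$, by \cite[Proposition 2.13]{CM15}.

(2) Suppose that $\Isom(X)$ is totally disconnected, so that $E$ is a point. Let $U$ be a compact open subgroup of $\prod_{j\ne i}\Isom(Y_j)$. A uniform lattice meets an open subgroup in a uniform lattice, so the preimage in $G$ of $\Isom(Y_i)\times U$ acts geometrically on $Y_i$. If $\Isom(X)$ is a Lie group, then each $\Isom(Y_i)$ is discrete or almost connected simple, and contains a uniform lattice \cite{Bor63}. In both cases (1) applies.

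(3) Write $\Isom(E)\times\prod_i\Isom(Y_i)=L\times T$, where $T$ collects the totally disconnected factors. Let $U<T$ be compact open. The preimage of $L\times U$ in $G$ is commensurated, and it maps with finite kernel onto a uniform lattice of $L$. So it is finite or of finite index. Accordingly $L$ or $T$ has no factors, and (2) applies.
\end{proof}

\subsection{Opposition and stationary measures}
We isolate the dynamical properties shared by the two kinds of factors.

\begin{defin}
Let $M$ be a compact metrizable $G$-space. An \emph{opposition} on $M$ is an open, symmetric, invariant relation with the following properties, where $\Opp(c)$ is the set of points opposite to $c$.
\begin{enumerate}
\item[(O1)] Any two points have a common opposite.
\item[(O2)] Every sequence in $G$ has a subsequence which, for some $c\in M$, is equicontinuous at each point of $\Opp(c)$.
\item[(O3)] For every $c\in M$, some sequence in $G$ converges pointwise on $\Opp(c)$ to a constant.
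\item[(O4)] Some minimal closed invariant set contains two opposite points.
\end{enumerate}
\end{defin}

The proof of part (1) below follows the treatment of mean proximality by Margulis \cite[Chapter VI]{Mar91}. For earlier results on stationary measures, see \cite{LB22} in rank one and \cite{CLB26} for affine buildings.

\begin{prop}\label{P:dyn}
Suppose that $M$ has an opposition, and let $\mu$ be generating.
\begin{enumerate}
\item There is a unique $\mu$-stationary measure $\nu$ on $M$, and $w_n\nu$ converges almost surely to a point mass.
\item $\nu(\Opp(c))=1$ for every $c\in M$.
\item Let $\lambda$ be the stationary measure of another generating measure. If $\gamma_n\in G$ and $\gamma_n\nu\to\delta_\xi$, then $\gamma_n\lambda\to\delta_\xi$.
\end{enumerate}
\end{prop}

\begin{proof}
We first show that the orbit closure of any probability measure on $M$ contains a point mass. The mass of the largest atom is upper semicontinuous. Let it attain its maximum $a$ on the orbit closure at $\kappa$, with $\kappa(\{x\})=a$. If $\kappa\ne\delta_x$, take $y\ne x$ in the support of $\kappa$, and take $c$ opposite to $x$ and $y$. Then $\kappa(\Opp(c))>a$, and (O3) produces a larger atom. So $\kappa=\delta_x$.

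It follows that any two non-empty closed invariant sets meet. Thus there is a unique minimal set $M_0$, and every orbit closure of measures contains $\delta_x$ for all $x\in M_0$. The points with no opposite in $M_0$ form a closed invariant set. By (O4) it does not contain $M_0$, so it is empty.

(1) Let $\nu$ be stationary, and fix a path as in (B1). By (O2) and the last remark, a subsequence of $(w_n)$ is equicontinuous at some $x\in M_0$, and we may assume $w_nx\to\xi$ along it. Given $\epsilon>0$, choose a neighbourhood $U$ of $x$ whose images along this subsequence have diameter less than $\epsilon$. Choose $\gamma$ with $\gamma\nu(U)>1-\epsilon$. Since $w_n\gamma\nu\to\nu_\infty$, the closed $2\epsilon$-ball at $\xi$ has $\nu_\infty$-measure at least $1-\epsilon$. Hence $\nu_\infty=\delta_\xi$, and uniqueness follows.

(2) The set $M_0$ carries a stationary measure, and supports of stationary measures are invariant. So $\nu$ and the $\check\mu$-stationary measure $\check\nu$ both have support $M_0$. By (O4) the open set of opposite pairs has positive $\check\nu\otimes\nu$-measure, and by (B2) it has full measure.

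Therefore $f(c):=1-\nu(\Opp(c))$ vanishes somewhere on $M_0$. This function is upper semicontinuous and satisfies $f(c)=\sum_g\mu(g)f(g^{-1}c)$. The set where it is maximal is thus closed and invariant, so it contains $M_0$. Hence $f=0$.

(3) Every subsequence of $(\gamma_n)$ has a further subsequence that is equicontinuous on some $\Opp(c)$. Along it, $\gamma_nx\to\xi$ for each $x\in\Opp(c)\cap M_0$, because neighbourhoods of $x$ have positive $\nu$-measure. This set has full $\lambda$-measure by (2).
\end{proof}

\subsection{Chambers and flats}
For the rest of this section, $Y$ has rank one or building type, and $G$ is a countable group acting cocompactly on $Y$ with no finite orbit in $\partial Y$. The action need not be proper. Write $\Ch=\Ch(Y)$.

If $Y$ has rank one, put $r:=1$. Call two points of $\Ch$ \emph{opposite} if they are joined by a line that bounds no flat half-plane.

If $Y$ has building type, let $r$ be the rank of the building, and assume that $G$ preserves types. Let $W$ be the Weyl group, $\ell$ its length function, $\omega_0$ its longest element, and $\pos:\Ch\times\Ch\to W$ the Weyl distance. Let $\Delta\subset S^{r-1}$ be the model chamber, $v_1,\dots,v_r$ its vertices, and $v_0$ their normalized sum. Write $c(v)$ for the point of type $v\in\Delta$ in the chamber $c$, so that
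$$\cos\angle(a(v),b(v'))=\langle v,\pos(a,b)v'\rangle .$$
We identify $c$ with its centre $c(v_0)$, which gives $\Ch$ the cone topology. Chambers $a,b$ are \emph{opposite} if $\pos(a,b)=\omega_0$, or equivalently $\angle(a,b)=\pi$. They then lie in a unique apartment, which is the union of the geodesics from $a$ to $b$. In it $a(v)$ is antipodal to $b(\iota v)$, where $\iota:=-\omega_0$.

\begin{lem}\label{L:chambers}
Let $Y$ have building type.
\begin{enumerate}
\item $\Ch$ is compact, and $c\mapsto c(v)$ is continuous for each $v\in\Delta$.
\item Suppose $(a_k,b_k)\to(a,b)$ and $\pos(a_k,b_k)=\omega$ for all $k$. If $\angle(a,b)\ge\angle(a_k,b_k)$, then $\pos(a,b)=\omega$. In particular, opposition is an open relation.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let points $z_k$ of type $v$ converge to $z$, and let $p$ be an antipode of $z$. By lower semicontinuity $\angle(z_k,p)\to\pi$. In an apartment containing $z_k$ and $p$, the antipode of $p$ has the type of $z$ and lies at distance $\pi-\angle(z_k,p)$ from $z_k$. So $z$ has type $v$, and in particular $\Ch$ is closed. If $c_k\to c$, any limit point $z$ of $c_k(v)$ has type $v$ and satisfies $\angle(z,c)\le\angle(v,v_0)$. Since $v$ is the unique point of $Wv$ nearest to $v_0$, we get $z=c(v)$.

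(2) Lower semicontinuity gives $\langle v_i,\pos(a,b)v_j\rangle\ge\langle v_i,\omega v_j\rangle$ for all $1\le i,j\le r$. By hypothesis the sum of these inequalities is an equality. So each of them is an equality.
\end{proof}

In both cases, for opposite $a,b$ let $P(a,b)$ be the union of the $r$-flats whose boundary contains $a$ and $b$. We claim that it is a non-empty closed convex set, with
\begin{equation}\label{E:parallel}
P(a,b)\cong\R^r\times(\text{a compact space}).
\end{equation}
Indeed, in building type these are the flats bounded by the apartment of $a$ and $b$. Such a flat exists, since a round sphere in the Tits boundary that bounds no hemisphere bounds a flat \cite[Proposition 2.1]{Lee00}, and hemispheres are excluded by dimension. Flats with the same boundary are parallel, so their union splits as a product. An unbounded second factor would give a flat half-space of dimension $r+1$, which is impossible in either case.

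\begin{lem}\label{L:proper}
Let $Y$ have building type. If $(a_k,b_k)\to(a,b)$ and all these pairs are opposite, then $d(o,P(a_k,b_k))$ is bounded.
\end{lem}

\begin{proof}
Let $x_k$ be the point of $P(a_k,b_k)$ nearest to $o$. If the claim fails, we may assume $x_k\to z\in\partial Y$. For $u\in a_k(\Delta)\cup b_k(\Delta)$, the ray from $x_k$ to $u$ lies in $P(a_k,b_k)$. Projection to this set is $1$-Lipschitz, so $h_u(x_k)\le h_u(o)=0$. By convexity $h_u\le0$ on $[o,x_k]$.

Passing to the limit and using \eqref{E:slope}, we get $\angle(u,z)\le\pi/2$ for all $u\in a(\Delta)\cup b(\Delta)$. Each point of $a(\Delta)$ has an antipode in $b(\Delta)$, so $\angle(u,z)=\pi/2$ on all of $a(\Delta)$. This is impossible, because $a(\Delta)$ has interior in an apartment containing it and $z$.
\end{proof}

\begin{prop}\label{P:opp}
The relation defined above is an opposition on $\Ch$.
\end{prop}

\begin{proof}
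Property (O3) has the same proof in both cases. Choose $g_k\in G$ with $g_k^{-1}o\to c$ and $g_ko\to q$. By Lemma \ref{L:pi}, $g_ka\to q$ for all $a\in\Opp(c)$.

\smallskip\noindent\emph{Rank one.}
The relation is open by \cite[Lemma III.3.1]{Bal95}. A sequence in $G$ has a subsequence that either converges in $\Isom(Y)$ or satisfies $g_k^{-1}o\to c$ and $g_ko\to q$ in $\partial Y$. In the second case $g_k\to q$ locally uniformly on $\Opp(c)$, by Lemma \ref{L:pi}. This gives (O2).

Let $f$ be a rank one isometry of $Y$, with fixed points $f^\pm$. By \cite[Lemma III.3.3]{Bal95}, $f^ka\to f^+$ for $a\ne f^-$, and $f^+$ belongs to the set $N$ of points that are opposite to all others. This set is $\Isom(Y)$-invariant, hence infinite, which gives (O1).

Let $M_0$ be a minimal set. It is infinite, so it contains a point $a\ne f^-$. By cocompactness there are $g_k\in G$ such that a subsequence of $g_kf^{-k}$ converges to some $\kappa\in\Isom(Y)$. Along it $g_ka\to\kappa f^+$, so $M_0$ meets $N$. This gives (O4).

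\smallskip\noindent\emph{Building type: properties (O1) and (O2).}
Property (O1) holds in any thick spherical building \cite[3.30]{Tit74}. For (O2), let $g_k\in G$ and $y_k:=g_k^{-1}o$. Choose $u_k\in\partial Y$ and $t_k\geq0$ with $d(y_k,\phi^{u_k}_{t_k}o)\le D$, and a chamber $c_k$ containing $u_k$. Pass to a subsequence with $c_k\to c$.

Let $a\in\Opp(c)$ and $a_k\to a$. By Lemma \ref{L:proper} there is $K$ such that, for large $k$, some flat whose boundary contains the chambers $c_k$ and $a_k$ passes within $K$ of $o$. On this flat $\phi^{a_k}_R$ and $\phi^{u_k}_{t_k}$ commute. Both maps are $1$-Lipschitz on $Y$, so
$$d\big(\phi^{a_k}_Ry_k,\ \phi^{u_k}_{t_k}\phi^{a_k}_Ro\big)\le D+2K\qquad\text{for all }R\ge0.$$
After enlarging $K$, the same holds with $a$ in place of $a_k$. Since $\phi^{a_k}_Ro\to\phi^a_Ro$, applying $g_k$ gives
$$\limsup_k d\big(\phi^{g_ka_k}_Ro,\ \phi^{g_ka}_Ro\big)\le2D+4K .$$
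The bound does not depend on $R$, so every limit point of $(g_ka_k,g_ka)$ lies on the diagonal. This is equicontinuity at $a$.

\smallskip\noindent\emph{Building type: property (O4).}
Let $M_0$ be a minimal set and $\mathcal R:=\pos(M_0\times M_0)$, so that $\mathcal R=\mathcal R^{-1}$. We show in three steps that $\omega_0\in\mathcal R$.

\emph{Step 1: if $a,b\in M_0$ and $c\in\Ch$, then $\pos(c,a)^{-1}\pos(c,b)\in\mathcal R$.}
Choose $g_k\in G$ with $g_k\phi^c_ko$ bounded, so that $g_k^{-1}o\to c$. Along a subsequence, $g_ko,\ g_ka,\ g_kb,\ g_kc$ converge to $q,a',b',c'$, and the translated rays converge to a line from $q$ to $c'$. Lower semicontinuity and Lemma \ref{L:pi} give
$$\pi\le\angle(c',a')+\angle(a',q)\le\angle(c,a)+\big(\pi-\angle(c,a)\big).$$
So equality holds throughout. Thus $a'$ lies in the apartment of $c'$ and $q$, and $\pos(c',a')=\pos(c,a)$ by Lemma \ref{L:chambers}. The same holds for $b'$. Inside an apartment we have $\pos(a',b')=\pos(c',a')^{-1}\pos(c',b')$, and $a',b'\in M_0$.

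\emph{Step 2: $\mathcal R$ contains every simple reflection.}
Suppose that $a,b\in M_0$ and $\pos(a,b)=s\omega$, with $s$ simple and $\ell(s\omega)>\ell(\omega)$. By thickness, the $s$-panel of $a$ contains a chamber $c$ different from $a$ and from the projection of $b$. Then $\pos(c,a)=s$ and $\pos(c,b)=s\omega$, so $\omega\in\mathcal R$ by Step 1.

Hence $\mathcal R$ is stable under deleting the first letter of a reduced word and, by symmetry, the last one. It follows that $\mathcal R\subseteq\langle J\rangle$, where $J$ is the set of simple reflections in $\mathcal R$. So $M_0$ lies in a single residue of type $J$. If $J$ were a proper subset, $G$ would fix the non-empty face defining this residue, contrary to our assumption.

\emph{Step 3.}
Choose $\omega\in\mathcal R$ with $\angle(v_0,\omega v_0)$ maximal. By Lemma \ref{L:chambers}(2), the condition $\pos(a,b)=\omega$ is open in $M_0\times M_0$. So the set of $b\in M_0$ for which such an $a\in M_0$ exists is open, invariant and non-empty. By minimality it is all of $M_0$.

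If $\omega\ne\omega_0$, take a simple $s$ with $\ell(\omega s)>\ell(\omega)$. By Step 2 there are $b,b'\in M_0$ with $\pos(b,b')=s$. Choose $a\in M_0$ with $\pos(a,b)=\omega$. Then $\omega s=\pos(a,b')\in\mathcal R$. But $v_0$ and $\omega v_0$ lie on the same side of the wall between $\omega\Delta$ and $\omega s\Delta$, so $\angle(v_0,\omega sv_0)>\angle(v_0,\omega v_0)$. This is a contradiction.
\end{proof}

\section{The Entropy Argument}\label{S:entropy}

To accommodate the Euclidean factor, we prove a version of Theorem \ref{T:strip} relative to a subgroup.

\begin{thm}\label{T:relative}
In the setting of Theorem \ref{T:strip}, let $\Lambda<G$ be a commensurated subgroup. Assume \textup{(S1)}, and assume in place of \textup{(S2)} that each set $\{g\in S(\eta,\xi):|\beta_+(g,\xi)|\le R\}$ meets finitely many cosets $g\Lambda$. Then the image $\xi\in B_+$ of the sample path satisfies
$$H(w_n\Lambda\mid\xi)=o(n).$$
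\end{thm}

\subsection{Pivots from independence}
Let $C$ bound the defects of $\beta_\pm$. After discarding an invariant null set, the function
$$u(\eta,\xi):=C+\sup_{h\in S(\eta,\xi)}|\beta_+(h,\xi)-\beta_-(h,\eta)|$$
is finite. Given $g\in G$, choose $h\in S(\eta,\xi)$ and write $h=g\cdot g^{-1}h$. Since $g^{-1}h\in S(g^{-1}\eta,g^{-1}\xi)$, we obtain
\begin{equation}\label{E:cohom}
|\beta_+(g,\xi)-\beta_-(g,\eta)|\le u(\eta,\xi)+u(g^{-1}\eta,g^{-1}\xi).
\end{equation}

Extend the increments to an independent sequence $(g_i)_{i\in\Z}$, and put $\mathcal F_t:=\sigma(g_i:i\le t)$. From now on $\xi\in B_+$ is the boundary point of the walk with increments $g_1,g_2,\dots$, and $\eta\in B_-$ that of the walk with increments $g_0^{-1},g_{-1}^{-1},\dots$. For $t\ge0$ put $\xi_t:=w_t^{-1}\xi$ and $\eta_t:=w_t^{-1}\eta$. The sequence $(\eta_t,\xi_t)$ is stationary with law $\nu_-\otimes\nu_+$. Moreover $\eta_t$ is $\mathcal F_t$-measurable, and $\xi_t$ is independent of $\mathcal F_t$. For $s<t$, set
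$$F^+_{s,t}:=\beta_+(w_s^{-1}w_t,\xi_s),\qquad F^-_{s,t}:=\beta_-(w_s^{-1}w_t,\eta_s),\qquad U_t:=u(\eta_t,\xi_t).$$
By \eqref{E:cohom} we have $|F^+_{s,t}-F^-_{s,t}|\le U_s+U_t$.

\begin{defin}
A time $t$ is \emph{$K$-pivotal} if $U_t\le K$ and $\P(U_t>K\mid\mathcal F_j)<1/4$ for every $j\ge t$.
\end{defin}

\begin{lem}\label{L:pivots}
The probability that $t$ is not $K$-pivotal is at most $5\P(U_0>K)$. There is a function $\Phi:G\to\R^d$ such that almost surely, for all $K$-pivotal times $s<t$,
$$|F^+_{s,t}-\Phi(g_{s+1}\cdots g_t)|\le4K .$$
\end{lem}

\begin{proof}
The first claim follows from Doob's inequality for the martingale $\P(U_t>K\mid\mathcal F_j)$.

Let $\Phi(g)$ be a coordinatewise median of $\beta_+(g,g\zeta)$, where $\zeta$ has law $\nu_+$. Fix $s<t$ and put $g=g_{s+1}\cdots g_t$. Since $F^+_{s,t}=\beta_+(g,g\xi_t)$, the vector $\Phi(g)$ is a conditional median of $F^+_{s,t}$ given $\mathcal F_t$. On the other hand, $F^-_{s,t}$ is $\mathcal F_t$-measurable. If $s$ and $t$ are pivotal, then
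$$\P\big(|F^+_{s,t}-F^-_{s,t}|>2K\mid\mathcal F_t\big)\le\P(U_s>K\mid\mathcal F_t)+\P(U_t>K\mid\mathcal F_t)<\tfrac12,$$
and so $|\Phi(g)-F^-_{s,t}|\le2K$. In the same event $|F^+_{s,t}-F^-_{s,t}|\le U_s+U_t\le2K$.
\end{proof}

\subsection{Pinning down the walk}
The next lemma makes the finiteness assumption uniform on a large set.

\begin{lem}\label{L:uniform}
For every $\delta>0$ there are $N$ and a set $A\subseteq B_-\times B_+$ of measure greater than $1-\delta$ such that, for almost every $(\eta,\xi)$ and every unit cube $Q\subset\R^d$, the set
$$\{g\in G:\ (g^{-1}\eta,g^{-1}\xi)\in A,\ \beta_+(g,\xi)\in Q\}$$
meets at most $N$ cosets of $\Lambda$.
\end{lem}

\begin{proof}
Given a finite set $F\subset G$ and constants $R,N_0$, let $A$ be the set of pairs $(\eta,\xi)$ such that:
\begin{itemize}
\item some $f\in F\cap S(\eta,\xi)$ has $|\beta_+(f,\xi)|\le R$;
\item the set $\{h\in S(\eta,\xi):|\beta_+(h,\xi)|\le R+2C+1\}$ meets at most $N_0$ cosets.
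\end{itemize}
Choosing $F$, $R$ and $N_0$ large, in this order, gives $A$ measure greater than $1-\delta$.

Let $g,g'$ belong to the set in the statement. Let $f\in F$ be given by the first condition for $(g'^{-1}\eta,g'^{-1}\xi)$. Then $h:=g^{-1}g'f$ lies in $S(g^{-1}\eta,g^{-1}\xi)$, and
$$|\beta_+(h,g^{-1}\xi)|\le|\beta_+(g',\xi)-\beta_+(g,\xi)|+|\beta_+(f,g'^{-1}\xi)|+2C\le1+R+2C.$$
So, for fixed $g$, the element $g'$ lies in one of $N_0$ sets $gh\Lambda F^{-1}$. Since $\Lambda$ is commensurated, $\Lambda F^{-1}$ is covered by finitely many left cosets.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:relative}]
Fix $\epsilon>0$, and let $\delta$ be given by Lemma \ref{L:rare} for the law $\mu$. Call the step $i$ \emph{good} if the times $i-1$ and $i$ are $K$-pivotal and $|F^+_{i-1,i}|\le L$. Otherwise call it \emph{bad}. Let $\mathcal G_n$ be the event that $0$ and $n$ are $K$-pivotal and $(\eta_n,\xi_n)\in A$. By Lemmas \ref{L:pivots} and \ref{L:uniform} and stationarity, we can fix $K$, $L$ and $A$ so that
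$$\P(i\text{ is bad})+\P(\mathcal G_n^c)<\delta\qquad\text{for all }i,n.$$
For $1\le i\le n$, put $R_i:=g_i$ if $i$ is bad or $\mathcal G_n$ fails, and $R_i:=*$ otherwise. The record $\mathcal P_n:=(R_1,\dots,R_n)$ satisfies $H(\mathcal P_n)\le\epsilon n$.

If the record contains no $*$, it determines $w_n$. Otherwise $\mathcal G_n$ holds, and the record shows which steps are bad. Let $s+1,\dots,t$ be a maximal run of bad steps in $\{1,\dots,n\}$. Each of the times $s,t$ is $0$, $n$, or an endpoint of a good step, so both are pivotal. Let $V_n$ be the sum of $\Phi(g_{s+1}\cdots g_t)$ over all these runs; it is a function of $\mathcal P_n$. Splitting $w_n$ into good steps and bad runs, Lemma \ref{L:pivots} gives
$$|\beta_+(w_n,\xi)-V_n|\le(L+4K+C)\,n .$$
Thus $\beta_+(w_n,\xi)$ lies in one of $O(n^d)$ unit cubes determined by $\mathcal P_n$. By Lemma \ref{L:uniform}, the data $(\mathcal P_n,\eta,\xi)$ leave $O(n^d)$ possibilities for $w_n\Lambda$. Finally, $\eta$ is independent of $(w_n,\xi)$, so
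$$H(w_n\Lambda\mid\xi)=H(w_n\Lambda\mid\eta,\xi)\le H(\mathcal P_n)+H(w_n\Lambda\mid\mathcal P_n,\eta,\xi)\le\epsilon n+O(\log n).\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:strip}]
For $B_+$, combine Theorem \ref{T:relative} for $\Lambda=\{e\}$ with Theorem \ref{T:criterion}. By (S1), condition (S2) also holds for $\beta_-$, so the same argument applies to $B_-$.
\end{proof}

\subsection{The Euclidean factor}
Suppose that $G$ acts on a Euclidean space by $g\cdot x=\rho(g)x+\tau(g)$, with $\rho(g)$ orthogonal. The group $\rho(G)$ may be non-amenable, so the rotation part can carry entropy. We show that the position, at unit scale, carries no more. Write $\lfloor\cdot\rfloor$ for the coordinatewise integer part.

\begin{lem}\label{L:euclid}
If $H(\mu)<\infty$, then $\liminf_n\frac1nH\big(\lfloor\tau(w_n)\rfloor\,\big|\,\rho(w_n)\big)=0$.
\end{lem}

\begin{proof}
Put $H_n:=H(\rho(w_n))$ and $h:=\inf_nH_n/n$. Given $\epsilon>0$, choose $\alpha$ with $H_\alpha\le\alpha(h+\epsilon)$. For $n=k\alpha$, write $w_n=z_1\cdots z_k$ with the $z_i$ independent of law $\mu^{*\alpha}$. Then
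$$H\big(\rho(z_1),\dots,\rho(z_k)\mid\rho(w_n)\big)=kH_\alpha-H_n\le\epsilon n .$$
By Lemma \ref{L:rare} there is a finite set $F\subset G$ such that recording the $z_i$ outside $F$, with their positions, has entropy at most $\epsilon k$. Since
$$\tau(w_n)=\sum_{i=1}^k\rho(z_1\cdots z_{i-1})\tau(z_i),$$
this record and the $\rho(z_i)$ determine $\tau(w_n)$ up to an error $O(k)$. So the entropy in the statement is at most $2\epsilon n+O(\log n)$.
\end{proof}

\subsection{Identification of the boundary}

\begin{proof}[Proof of Theorem \ref{T:main}]
Let $G_0<G$ be a finite index subgroup that preserves each factor, and preserves types in the factors of building type. Let $\mu_0$ be as in (B3). By Theorem \ref{T:CM}(2) and Proposition \ref{P:opp}, Proposition \ref{P:dyn} applies to the action of $G_0$ on each $\Ch(Y_i)$.

Let $\nu$ be a $\mu$-stationary measure on $\Ch(X)$. It is $\mu_0$-stationary, so along the return times to $G_0$ each marginal of $w_n\nu$ tends to a point mass. By (B1), $w_n\nu\to\delta_\xi$ almost surely. Hence $\nu$ is unique, and $(\Ch(X),\nu)$ is a boundary for both $\mu$ and $\mu_0$, with the same limit $\xi$. Likewise $\Ch(X)$ carries a measure $\check\nu$ that makes it a $\check\mu_0$-boundary. By Proposition \ref{P:dyn}(2), for $\check\nu\otimes\nu$-almost every $(\eta,\xi)$ the components $\eta^i$ and $\xi^i$ are opposite for all $i$.

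Now let $H(\mu)<\infty$. Take $\Lambda$ from Theorem \ref{T:CM}(3). By Bieberbach's theorem we may assume that $\Lambda<G_0$ and that it acts on $E$ as a lattice of translations. We apply Theorem \ref{T:relative} to $(G_0,\mu_0)$. Put $Y:=\prod_iY_i$, fix $o=(o_i)\in Y$, and choose $D_0$ such that $G_0o$ is $D_0$-dense in $Y$. Define
$$P(\eta,\xi):=\prod_iP(\eta^i,\xi^i),\qquad S(\eta,\xi):=\{g\in G_0:d(go,P(\eta,\xi))\le D_0\}.$$
These strips are non-empty and equivariant. They are measurable, since by Arzel\`a--Ascoli the condition $g\in S(\eta,\xi)$ is closed in the set of opposite pairs.

For each factor $Y_i$ and each vertex $v_j$ of its model chamber, put
\begin{align*}
\beta_+(g,\xi)_{ij}&:=h_{\xi^i(v_j)}(o_i)-h_{\xi^i(v_j)}(go_i),\\
\beta_-(g,\eta)_{ij}&:=h_{\eta^i(\iota v_j)}(go_i)-h_{\eta^i(\iota v_j)}(o_i).
\end{align*}
A rank one factor contributes one coordinate, defined using $\xi^i$ and $\eta^i$ themselves. The maps $\beta_\pm$ are continuous cocycles.

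In the splitting \eqref{E:parallel}, the functions $h_{\xi^i(v_j)}$ and $h_{\eta^i(\iota v_j)}$ are affine functions of the flat coordinate, with opposite linear parts. Their sum is therefore constant on $P(\eta^i,\xi^i)$, which gives (S1).

The $v_j$ form a basis, so the elements $g\in S(\eta,\xi)$ with $|\beta_+(g,\xi)|\le R$ move $o$ a bounded distance in $Y$. For each such $g$ there is $l\in\Lambda$ such that $(gl)^{-1}$ moves the origin of $E$ a bounded distance. Since $\Lambda$ has bounded orbits in $Y$ and $G$ acts properly on $X$, there are finitely many possibilities for $gl$. So these elements lie in finitely many cosets of $\Lambda$.

Theorem \ref{T:relative} now gives $H(w_n\Lambda\mid\xi)=o(n)$ for the $\mu_0$-walk. The coset $g\Lambda$ determines $\rho(g)$. Since $\tau(gl)=\tau(g)+\rho(g)\tau(l)$, it contains boundedly many elements with a given value of $\lfloor\tau\rfloor$. Therefore
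$$H(w_n\mid\xi)\le H(w_n\Lambda\mid\xi)+H\big(\lfloor\tau(w_n)\rfloor\,\big|\,\rho(w_n)\big)+O(1).$$
By Lemma \ref{L:euclid} and Theorem \ref{T:criterion}, $(\Ch(X),\nu)$ is the Poisson boundary of $(G_0,\mu_0)$.

Finally, a bounded $\mu$-harmonic function restricts to a $\mu_0$-harmonic one. Its limit along the $\mu$-walk can be computed at the return times, so it is a function of $\xi$. Thus $(\Ch(X),\nu)$ is also the Poisson boundary of $(G,\mu)$.
\end{proof}

\begin{coro}
The groups in Theorem \ref{T:main} have a universal boundary.
\end{coro}

\begin{proof}
Let $K$ be the space of probability measures on $\Ch(X)$, and let the base point be the stationary measure $\lambda$ of one fixed generating measure. Write $w_n=\gamma_nr_n$, with $\gamma_n\in G_0$ and $r_n$ in a finite set. For some constant $C$ we have $r_n^{-1}\nu\le C\nu$ and $r_n\lambda\le C\lambda$. So $w_n\nu\to\delta_\xi$ implies $\gamma_n\nu\to\delta_\xi$. Proposition \ref{P:dyn}(3), applied in each factor, gives $\gamma_n\lambda\to\delta_\xi$. Hence $w_n\lambda\to\delta_\xi$.
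\end{proof}

\section{Groups without a universal boundary}\label{S:obstruction}

Let $Z$ be the hyper-FC-centre of $G$; it is amenable. Bars denote images in $\bar G:=G/Z$. Suppose that $\bar G$ is not $C^*$-simple. Then it is non-trivial, and all its non-trivial conjugacy classes are infinite. By Kennedy's theorem \cite[Theorem 1.1]{Ken20}, $\bar G$ has an amenable subgroup all of whose conjugates meet a fixed finite set of non-trivial elements. Lifting to $G$, we get an amenable subgroup $A<G$, a finite set $P\subset G\setminus Z$, and for each $w\in G$ an element
$$h(w)\in P\qquad\text{with}\qquad w^{-1}h(w)w\in A .$$

\begin{prop}\label{P:bad}
Let $K$ be a compact metrizable $G$-space and $x\in K$. There is a fully supported measure $\mu$ on $G$ of finite entropy such that:
\begin{enumerate}
\item every element of $G\setminus Z$ moves almost every point of the Poisson boundary;
\item if $w_nx$ converges almost surely, then its limit is almost surely fixed by some element of $P$.
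\end{enumerate}
\end{prop}

Switching elements and records come from \cite{FHTV19}, and the proof of (1) is the forest argument of \cite{EK23}. The new point is the choice of jumps that yields (2).

\subsection{Switching elements}
Call a sequence $(\sigma_j)$ in $G$ \emph{switching} if $\bar\sigma_j^{-1}z\bar\sigma_j$ leaves every finite set, for each $z\ne e$ in $\bar G$. Such sequences exist. Indeed, the solutions of $\sigma^{-1}z\sigma=z'$ lie in one coset of a subgroup of infinite index, and by B.~H.~Neumann's lemma finitely many such cosets cannot cover $\bar G$.

Let $K_\infty\subseteq K$ be the set of limits of $\sigma_jx$ along switching sequences. It is non-empty and $G$-invariant, and it is closed by a diagonal argument. Since $A$ is amenable, $K_\infty$ carries an $A$-invariant probability measure $\kappa$.

For a finite set $D\subset G$, call a finite set $\Sigma\subset G$ \emph{$D$-switching} if $\bar D\bar\Sigma\bar D$ is disjoint from $\bar D$ and, for $u,v\in D$ and $\sigma\in\Sigma$, the product $\bar u\bar\sigma\bar v$ determines $\bar u$.

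\begin{lem}\label{L:switch}
Given a finite set $D$ and points $y_1,\dots,y_N\in K_\infty$, there is a $D$-switching set of $N$ elements $\sigma_1,\dots,\sigma_N$ with each $\sigma_jx$ arbitrarily close to $y_j$.
\end{lem}

\begin{proof}
Choose the $\sigma_j$ in turn, each far along a switching sequence for $y_j$. An equality $\bar u\bar\sigma_j\bar v=\bar u'\bar\sigma_j\bar v'$ gives $\bar\sigma_j^{-1}(\bar u'^{-1}\bar u)\bar\sigma_j\in\bar D\bar D^{-1}$, which forces $\bar u=\bar u'$. Making $\bar D\bar\sigma_j\bar D$ disjoint from $\bar D$ and from the earlier sets $\bar D\bar\sigma_i\bar D$ excludes only finitely many values of $\bar\sigma_j$.
\end{proof}

\subsection{The measure}
Fix a continuous injection $\varphi$ of $K$ into the unit ball of $\ell^2$, and put $\psi_h(y):=\varphi(hy)-\varphi(y)$. Then $\|\psi_h\|\le2$, and $\psi_h$ vanishes exactly at the fixed points of $h$. Since $h(w)$ preserves $w\kappa$,
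\begin{equation}\label{E:mean}
\int\psi_{h(w)}(wy)\,d\kappa(y)=0\qquad\text{for all }w\in G.
\end{equation}

Enumerate $G=\{e_1,e_2,\dots\}$. We will choose sets $\Sigma_l$ with $l^2$ elements and take
$$\mu:=\sum_{l\ge1}\frac{\mu_l}{l(l+1)},\qquad\mu_l:=\frac1l\,\delta_{e_l}+\Big(1-\frac1l\Big)\mathrm{Unif}(\Sigma_l).$$
This measure has full support. It has finite entropy, because $H(\mu_l)\le\log(l^2+1)$.

We sample a step by first choosing its \emph{level} $l$. Let $T_k$ be the time of the first step of level at least $k$, and let $\lambda_k$ be the law of $w_{T_k-1}$. It depends only on $\mu_1,\dots,\mu_{k-1}$.

Suppose that $\Sigma_k$ and finite sets $D_k$ have been chosen for $k<l$. Let $D_l$ be a finite set containing $D_k$ and $D_k\Sigma_kD_k$ for $k<l$, and all products of at most $l^2$ elements of $\{e,e_1,\dots,e_l\}\cup\Sigma_1\cup\dots\cup\Sigma_{l-1}$. Sample $N=l^2$ independent points $y_j$ from $\kappa$. By \eqref{E:mean},
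$$\E\sum_{k\le l}\int\Big\|\frac1N\sum_{j=1}^N\psi_{h(w)}(wy_j)\Big\|^2d\lambda_k(w)\le\frac{4l}N=\frac4l .$$
Fix points $y_j\in K_\infty$ for which the sum is at most $4/l$. By Lemma \ref{L:switch} and dominated convergence, there is a $D_l$-switching set $\Sigma_l=\{\sigma_1,\dots,\sigma_N\}$ for which the same sum, with $\sigma_jx$ in place of $y_j$, is at most $9/l$. This completes the construction, and gives
\begin{equation}\label{E:sample}
\int\Big\|\int\psi_{h(w)}(wgx)\,d\mu_l(g)\Big\|\,d\lambda_k(w)\le\frac3{\sqrt l}+\frac2l\le\frac5{\sqrt l}\qquad\text{for all }k\le l .
\end{equation}

\begin{proof}[Proof of Proposition \ref{P:bad}]
(1) The sets $W_k:=\bar D_k\bar\Sigma_k\bar D_k$ are pairwise disjoint. Define the \emph{parent} of $\bar u\bar\sigma\bar v\in W_k$ to be $\bar u$. It lies in no $W_l$ with $l\ge k$. So an element has at most one \emph{ancestor} (iterated parent) in each $W_k$. For a path $\mathbf w=(w_n)$, let $\mathcal A(\mathbf w)$ be the set of elements that are ancestors of $\bar w_n$ for all large $n$. This is invariant under the time shift, so it defines a function on the Poisson boundary.

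Consider the following three events:
\begin{itemize}
\item the first two steps of level at least $k$ both have level $k$;
\item the step at time $T_k$ has level $k$ and is drawn from $\delta_{e_k}$;
\item $T_{k+1}>k^2$.
\end{itemize}
Their probabilities are $(k+1)^{-2}$, $\ (k(k+1))^{-1}$ and $(1-\frac1{k+1})^{k^2}$. By Borel--Cantelli, almost surely none of them occurs for large $k$.

Let $k_1<k_2<\cdots$ be the values of $k$ with $T_k<T_{k+1}$, and put $t_i:=T_{k_i}$, so that $t_{i+1}=T_{k_i+1}$. Fix $g\in G$. For large $i$ and $t_i\le n<t_{i+1}$, we have
$$gw_n=(gw_{t_i-1})\cdot g_{t_i}\cdot(g_{t_i+1}\cdots g_n)\in D_{k_i}\Sigma_{k_i}D_{k_i}.$$
Thus $\bar g\bar w_n$ lies in $W_{k_i}$ and has parent $\bar g\bar w_{t_i-1}$. Iterating, we find that
$$\mathcal A(g\mathbf w)\cap W_{k_{i-1}}=\{\bar g\bar w_{t_i-1}\}\qquad\text{for all large }i .$$
If $g\notin Z$, it follows that $\mathcal A(g\mathbf w)\ne\mathcal A(\mathbf w)$ almost surely.

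(2) Put $u_k:=w_{T_k-1}$. The step at time $T_k$ is independent of $u_k$, and its law is a convex combination of the $\mu_l$ with $l\ge k$. So \eqref{E:sample} gives
$$\E\,\big\|\,\E[\psi_{h(u_k)}(w_{T_k}x)\mid u_k]\,\big\|\le5/\sqrt k .$$
Suppose that $w_nx\to\xi$ almost surely. Since $T_k\to\infty$, both $u_kx$ and $w_{T_k}x$ tend to $\xi$. As $P$ is finite, $\psi_{h(u_k)}(w_{T_k}x)-\psi_{h(u_k)}(u_kx)$ tends to zero in $L^1$. Hence $\E\|\psi_{h(u_k)}(u_kx)\|\to0$, and so $\min_{h\in P}\|\psi_h(\xi)\|=0$ almost surely.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:obstruction}]
If $G/Z$ is not $C^*$-simple, the two parts of Proposition \ref{P:bad} show that no pair $(K,x)$ is a universal boundary. The statement on normal subgroups follows because $C^*$-simple groups have trivial amenable radical. In particular, an amenable group with a universal boundary equals its hyper-FC-centre, and if it is finitely generated then it is virtually nilpotent. Conversely, all Poisson boundaries of a virtually nilpotent group are trivial, so a point is a universal boundary. For these last two facts see \cite{FHTV19} and the references there.
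\end{proof}

\end{document}
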